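\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\genK}{\mathsf{K}}
\newcommand{\ad}{\mathrm{ad}_q}
\newcommand{\Ffo}{\mathfrak{F}_{\mathrm{fo}}}

\begin{document}

\title[Ultrapowers with trivial fundamental group]{Ultrapowers with trivial fundamental group}
\author{Claude}
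\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $q$-Gaussian factor $M=\Gamma_q(\R^n)$, whose product can be described by the iHopf algebra of a Borel quantum group without Serre relations. For $0<|q|<1$ and $n$ large, we prove that the amplifications $M^t$, $t>0$, have pairwise non-isomorphic ultrapowers. Thus the first-order fundamental group of $M$ is trivial, and so is the fundamental group of every ultrapower of $M$. This gives a negative answer to the question whether every II$_1$ factor is elementarily equivalent to its amplifications. Moreover, $M$ is not elementarily equivalent to any interpolated free group factor.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\subsection{Background}
A II$_1$ factor $M$ has amplifications $M^t$ for all $t>0$. Its fundamental group, defined by Murray and von Neumann, is $\mathfrak F(M)=\{t\mid M^t\cong M\}$. The first factor with $\mathfrak F(M)=\{1\}$ was found by Popa \cite{Po06a}.

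Two II$_1$ factors are elementarily equivalent, written $M\equiv N$, if they have the same first-order theory. This happens exactly when they have isomorphic ultrapowers; see \cite{FHS14a,FHS14b}. Boutonnet, Chifan and Ioana \cite{BCI17} found a continuum of classes among McDuff factors. Chifan, Ioana and Kunnawalkam Elayavalli \cite{CIK23} found the first two inequivalent factors without property Gamma. The first-order fundamental group is
\[
\Ffo(M)=\{t>0\mid M^t\equiv M\}.
\]
It contains $\mathfrak F(M^{\mathcal U})$ for every ultrafilter $\mathcal U$. A basic question of the subject asks whether $\Ffo(M)$ can differ from $\R_{>0}$, and in particular whether $M\equiv M_2(M)$ always holds; see \cite{FHS14b,GH23,GP23}. We are not aware of an earlier example with $\Ffo(M)\neq\R_{>0}$. The usual rigidity arguments meet two obstacles here. A deformation of $M$ need not be continuous on $M^{\mathcal U}$, and a relation in $M^{\mathcal U}$ holds only approximately in $M$.

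Our examples are the $q$-Gaussian factors $\Gamma_q(\R^n)$ of Bo\.zejko and Speicher \cite{BS91,BKS97}. Guionnet and Shlyakhtenko \cite{GS14} proved that $\Gamma_q(\R^n)\cong L(\mathbb F_n)$ when $|q|$ is small in terms of $n$. For infinitely many generators, $q\neq0$ was separated from $q=0$ in \cite{BCKW23,Ca23}, and Ding and Yang \cite{DY26} showed that the factor determines $q$. These results concern isomorphism of the algebras themselves, not of their ultrapowers.

The iHopf algebra of \cite{CLPRW25} is a second multiplication on a Hopf algebra with a Hopf pairing. Chen, Ruan and Zhu \cite{CRZ26} obtain the Serre relations of iquantum supergroups by converting explicitly between the two multiplications. A similar conversion appears in Section \ref{sec:rel}. The Borel algebra relevant to us has no Serre relations, and its iHopf multiplication is the classical Wick product of \cite{BKS97,EP03}. Conversion nevertheless produces relations, which hold on average over the generators with an error tending to $0$ as $n\to\infty$.

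\subsection{Goal}
We prove that $\Ffo(\Gamma_q(\R^n))=\{1\}$ for $q\ne0$ and $n$ large. The averaged relations tolerate errors, so they pass to every elementarily equivalent factor. We then show that they have no solution in a small corner of $\Gamma_q(\R^n)$.

\subsection{Main results}
Fix $0<|q|<1$ and put $\kappa=(1-|q|)^{-1}$. Let $X_1,\dots,X_n$ be the standard generators of $\Gamma_q(\R^n)$, and let $D$ be the degree operator on $L^2(\Gamma_q(\R^n))$. The averaged relations are the following.

\begin{alphatheorem}[Theorem \ref{relations}]
The operator $T_X\colon a\mapsto\frac1n\sum_jX_jaX_j$ on $L^2(\Gamma_q(\R^n))$ and the $n\times n$ matrix of $q$-commutators satisfy
\[
\|T_X-q^D\|\le 4\kappa n^{-1/2},\qquad
\tfrac1n\big\|[X_jX_i-qX_iX_j]_{i,j}\big\|\le7\kappa n^{-1/2}.
\]
\end{alphatheorem}

Our main result answers the question above.

\begin{alphatheorem}[Theorem \ref{main}]
There is $n_0(q)$ such that, for $n\ge n_0(q)$ and $M=\Gamma_q(\R^n)$,
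\[
M^s\equiv M^t\iff s=t .
\]
In particular $\Ffo(M)=\{1\}$, and $\mathfrak F(M^{\mathcal U})=\{1\}$ for every ultrafilter $\mathcal U$.
\end{alphatheorem}

For large $n$ these factors do not have property Gamma \cite{Sn04}. Hence a single stable isomorphism class of full factors contains a continuum of first-order theories. The same method also compares different factors.

\begin{alphatheorem}[Theorem \ref{others}]\label{C}
For $n\geq n_0(q)$, the factor $\Gamma_q(\R^n)$ is not elementarily equivalent to $L(\mathbb F_r)$ for any $1<r\le\infty$. Given $q'\in(-1,1)$ and $m\ge2$, for all large $n$ it is not elementarily equivalent to any amplification of $\Gamma_{q'}(\R^m)$.
\end{alphatheorem}

Several tools come from earlier work. Operators like $T_X$ appear in \cite{Sn04,No04,BCKW23,Ca23}. Doubling the parameter of a malleable deformation by a reflection, and combining this with spectral gap, are ideas of Popa \cite{Po06b,Po08}. Avsec \cite{Av11} studied the rotation deformation of $q$-Gaussian algebras and the coarse part of its bimodule. The two main new steps are Proposition \ref{gap}, which prevents errors from accumulating under doubling, and Proposition \ref{corner}, which detects the trace of a corner.

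\subsection{Organization}
Section \ref{prelim} fixes notation and describes $q$-Gaussian algebras as iHopf algebras. In Section \ref{sec:rel} we derive the averaged relations and transfer them to elementarily equivalent factors. Section \ref{sec:rigid} proves that their solutions are rigid. Section \ref{sec:corner} analyses small corners. The main theorems are deduced in Section \ref{sec:app}.

\section{Preliminaries}\label{prelim}

In this section we collect standard facts on bimodules, ultrapowers and $q$-Gaussian algebras.

\subsection{Bimodules and ultrapowers}
Every II$_1$ factor, including a corner of another one, carries its normalized trace $\tau$ and the associated norms $\|\cdot\|_1,\|\cdot\|_2$. The operator norm is $\|\cdot\|$, and $\langle a,b\rangle=\tau(b^*a)$. For $N\subset\tilde N$ we write $E_N$ for the trace-preserving conditional expectation and $\tilde N\ominus N$ for its kernel in $\tilde N$.

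An $N$-$N$ bimodule is \emph{coarse} if it embeds in a multiple of $L^2(N)\otimes L^2(N)$. Coarseness passes to corners and matrix amplifications. A vector $\xi$ is \emph{subtracial} if $\langle x\xi,\xi\rangle\le\tau(x)$ and $\langle\xi x,\xi\rangle\le\tau(x)$ for all $x\in N_+$. Contractions in $\tilde N$ are subtracial vectors of $L^2(\tilde N)$. Orthogonal projections onto subbimodules preserve subtraciality.

We use the Keisler--Shelah theorem: $M\equiv N$ if and only if $M^{\mathcal V}\cong N^{\mathcal U}$ for some ultrafilters $\mathcal U,\mathcal V$; see \cite{FHS14a,GH23}. Since $(M^t)^{\mathcal U}\cong(M^{\mathcal U})^t$, the relation $M\equiv N$ implies $M^t\equiv N^t$. Hence $\Ffo(M)$ is a subgroup of $\R_{>0}$.

We write $\Av_j=\frac1n\sum_{j=1}^n$. For $n$-tuples $Y,Z$ put
\[
\|Y\|_2=\big(\Av_j\|Y_j\|_2^2\big)^{1/2},\qquad T_Z\xi=\Av_jZ_j\xi Z_j .
\]
The operator $T_Z$ acts on every bimodule over an algebra containing $Z$.

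\subsection{iHopf algebras}
Let $V$ be a finite-dimensional real Hilbert space and $T(V)$ the tensor algebra of its complexification. We denote its product, concatenation, by a dot. For a word $u=f_1\cdots f_k$ in vectors of $V$, put $|u|=k$. Let $u_J$ be the subword indexed by $J\subset\{1,\dots,k\}$, and $u_{\hat a}$ the word with $f_a$ omitted. For $e\in V$ define
\begin{equation}\label{lr}
\begin{aligned}
\ell(e)u&=e\cdot u,&\qquad \ell(e)^*u&=\sum_aq^{a-1}\langle e,f_a\rangle u_{\hat a},\\
r(e)u&=u\cdot e,& r(e)^*u&=\sum_aq^{k-a}\langle e,f_a\rangle u_{\hat a}.
\end{aligned}
\end{equation}

Let $\mathbf B$ be the Hopf algebra generated by $T(V)$ and an invertible group-like element $\genK$, with
\[
\genK\cdot f=q^{-1}f\cdot\genK,\qquad \Delta(f)=f\otimes1+\genK\otimes f\qquad(f\in V).
\]
It has a Hopf pairing with $\psi(\genK,\genK)=q^{-1}$, $\psi(e,f)=\langle e,f\rangle$ and $\psi(\genK,f)=\psi(f,\genK)=0$. The iHopf algebra $\mathbf B^\imath$ of \cite{CLPRW25} is the space $\mathbf B$ with the associative product
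\[
a\circ b=\sum\psi(b_{(2)},a_{(1)})\,a_{(2)}\cdot b_{(1)}.
\]

\begin{lem}\label{conversion}
The element $\genK$ is central in $\mathbf B^\imath$. For $e\in V$ and $u\in T(V)$,
\[
e\circ u=\ell(e)u+\genK\circ\ell(e)^*u,\qquad u\circ e=r(e)u+\genK\circ r(e)^*u .
\]
\end{lem}

\begin{proof}
Both $\genK\circ(\genK^m\cdot u)$ and $(\genK^m\cdot u)\circ\genK$ equal $q^{-m}\genK^{m+1}\cdot u$. Expanding $\Delta(u)$ for $u=f_1\cdots f_k$ gives
\begin{align*}
e\circ u&=e\cdot u+\sum_a\langle e,f_a\rangle f_1\cdots f_{a-1}\cdot\genK\cdot f_{a+1}\cdots f_k,\\
u\circ e&=u\cdot e+\sum_aq^{1-a}\langle e,f_a\rangle u_{\hat a}\cdot\genK .
\end{align*}
It remains to move $\genK$ to the left.
\end{proof}

Thus $\mathbf B^\imath/(\genK-1)$ is the space $T(V)$ with a new product. Left and right multiplication by $e$ are $\ell(e)+\ell(e)^*$ and $r(e)+r(e)^*$. \emph{From now on juxtaposition denotes this product, and the dot denotes concatenation.}

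\subsection{$q$-Gaussian algebras}
This subsection applies to all $q\in(-1,1)$, with $0^0=1$; see \cite{BS91,BKS97}. There is a unique inner product on $T(V)$ for which $\|1\|=1$ and the starred operators in \eqref{lr} are the adjoints of the unstarred ones. The completion is the Fock space $\cF(V)=\bigoplus_k\cF^k(V)$, with degree operator $D$. Reversal of words, $u\mapsto u^{\mathrm{rev}}$, is unitary.

The operators $\ell(e)+\ell(e)^*$ generate the von Neumann algebra $\Gamma_q(V)$. The vector $1$ defines a faithful trace, and $T(V)\subset\Gamma_q(V)\subset L^2(\Gamma_q(V))=\cF(V)$. For $\dim V\geq2$ this algebra is a II$_1$ factor \cite{Ri05}.

From \eqref{lr} we read off the Leibniz rules
\begin{equation}\label{leibniz}
\begin{aligned}
\ell(e)^*(u\cdot w)&=\ell(e)^*u\cdot w+q^{|u|}u\cdot\ell(e)^*w,\\
r(e)^*(u\cdot w)&=u\cdot r(e)^*w+q^{|w|}r(e)^*u\cdot w .
\end{aligned}
\end{equation}
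For orthonormal vectors $e_i$, put $\ell_i=\ell(e_i)$ and $r_i=r(e_i)$. Then $\ell_ir_j=r_j\ell_i$ and
\begin{equation}\label{comm}
\begin{aligned}
\ell_i^*\ell_j&=\delta_{ij}+q\ell_j\ell_i^*,&\qquad \ell_i^*r_j&=r_j\ell_i^*+\delta_{ij}q^D,\\
r_i^*r_j&=\delta_{ij}+qr_jr_i^*,& r_i^*\ell_j&=\ell_jr_i^*+\delta_{ij}q^D.
\end{aligned}
\end{equation}
The adjoint of concatenation $\cF(V)\otimes\cF^j(V)\to\cF(V)$ is
\begin{equation}\label{Delta}
\Delta_j(u)=\sum_{|J|=j}q^{\mathrm{inv}(J)}u_{J^c}\otimes u_J,\qquad
\mathrm{inv}(J)=\#\{a<b\mid a\in J,\ b\notin J\}.
\end{equation}

Put $\kappa=(1-|q|)^{-1}$ and $C_q=\prod_{k\ge1}(1-|q|^k)^{-1}$. We use the following estimates from \cite{Bo99,No04}:
\begin{gather}
\textstyle\sum_i\ell_i\ell_i^*\le\kappa,\qquad\sum_ir_ir_i^*\le\kappa,\qquad\|\Delta_j\|\le C_q^{1/2},\label{rows}\\
\|x\|\le C_q^{3/2}(k+1)\|x\|_2\qquad(x\in\cF^k(V)).\label{bozejko}
\end{gather}
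The bounds \eqref{rows} hold because, in each degree, the positive operators $\sum\ell_i\ell_i^*$, $\sum r_ir_i^*$ (summed over a basis) and $\Delta_j\Delta_j^*$ are linear combinations of permutations of the letters. Their spectral radii are at most the sums of the absolute values of the coefficients. Estimate \eqref{bozejko} is Bo\.zejko's inequality. By reversal, concatenation $\cF^j(V)\otimes\cF(V)\to\cF(V)$ also has norm at most $C_q^{1/2}$.

\section{Averaged relations and ultrapowers}\label{sec:rel}

Fix $0<|q|<1$, and put
\[
R=2\sqrt\kappa,\qquad \Lambda=C_q^3\sum_{k\ge0}(k+1)^2|q|^k .
\]
For a tuple $Z$ let $c_{ij}(Z)=Z_jZ_i-qZ_iZ_j$. The generators $X_i=\ell_i+\ell_i^*$ of $\Gamma_q(\R^n)$ have norm at most $R$.

\begin{thm}\label{relations}
On $\cF(\R^n)$ we have $\|T_X-q^D\|\le4\kappa/\sqrt n$. The matrix $C=[c_{ij}(X)]_{i,j}$ satisfies $\|C\|\le7\kappa\sqrt n$.
\end{thm}

\begin{proof}
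Lemma \ref{conversion} and \eqref{comm} give
\[
T_X=q^D+\Av_j(\ell_jr_j+\ell_j^*r_j^*+\ell_jr_j^*+r_j\ell_j^*).
\]
By \eqref{rows}, $\|\sum_j\ell_jr_j\|\le\kappa\sqrt n$ and $\|\sum_j\ell_jr_j^*\|\le\kappa$. The other two sums are the adjoints of these. This proves the first estimate.

In the same way,
\[
c_{ij}(X)=(\ell_j\ell_i-q\ell_i\ell_j)+(\ell_j^*\ell_i^*-q\ell_i^*\ell_j^*)+(1-q^2)\ell_j\ell_i^*+(1-q)\delta_{ij}.
\]
Note that the terms $\ell_i\ell_j^*$ have cancelled. Each row of $[\ell_j\ell_i]_{i,j}$ and of $[\ell_i\ell_j]_{i,j}$ has norm at most $\kappa$. So these two matrices and their adjoints have norm at most $\kappa\sqrt n$. Finally, for vectors $\xi_j$,
\[
\sum_i\Big\|\sum_j\ell_j\ell_i^*\xi_j\Big\|^2\le\kappa\sum_{i,j}\|\ell_i^*\xi_j\|^2\le\kappa^2\sum_j\|\xi_j\|^2 .
\]
Hence $\|C\|\le4\kappa\sqrt n+\kappa+2\le7\kappa\sqrt n$.
\end{proof}

Operator norm estimates of this kind need not lift from an ultrapower. We therefore keep only the following consequences.

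\begin{dfn}\label{adm}
Let $N$ be a II$_1$ factor and $\eta>0$. A tuple $Z$ of self-adjoint elements of $N$ with $\|Z_j\|\le R$ is \emph{$\eta$-admissible} if:
\begin{enumerate}
\item[(A1)] $|\tau(b^*T_Za)|\le\Lambda\|a\|_1\|b\|_1+\eta\|a\|\|b\|$ for all $a,b\in N$;
\item[(A2)] $\|T_Za-\tau(a)1\|_2\le|q|\,\|a-\tau(a)1\|_2+\eta\|a\|$ for all $a\in N$;
\item[(A3)] $\Av_j\Av_k\|\Av_i\,c_{ik}(Z)^*c_{ij}(Z)\|_2^2\le\eta^4$;
\item[(A4)] $\|T_Z\xi\|\le\eta$ for every subtracial vector $\xi$ of a coarse $N$-$N$ bimodule.
\end{enumerate}
\end{dfn}

Let $a_1,\dots,a_n$ have norm at most $R$ in a II$_1$ factor containing $N$. Then (A3) gives
\begin{equation}\label{box}
\Av_i\|\Av_jc_{ij}(Z)a_j\|_2^2=\Av_j\Av_k\,\tau\big(a_k^*(\Av_ic_{ik}(Z)^*c_{ij}(Z))a_j\big)\le R^2\eta^2 .
\end{equation}

Condition (A4) refers to bimodules, but it follows from a condition inside $N$.

\begin{lem}\label{finite-rank}
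Let $N$ be a separable II$_1$ factor and $Z$ a self-adjoint tuple in $N$. Let $F(a)=\sum_\nu\tau(y_\nu a)z_\nu$ be a finite sum with $y_\nu,z_\nu\in N$. If $\|T_Za-Fa\|_2\le\delta\|a\|$ for all $a\in N$, then {\rm(A4)} holds with $\eta=2\delta$.
\end{lem}

\begin{proof}
Let $\omega$ be a free ultrafilter on $\mathbb N$. The hypothesis persists for $a\in N^\omega$, and $F$ vanishes on $N^\omega\ominus N$. By Popa's theorem \cite{Po95}, every separable subalgebra of $N^\omega$ is free from some Haar unitary of $N^\omega$. Hence $N^\omega$ contains a standard free semicircular family $s_1,s_2,\dots$ which is free from $N$.

Let $\mathcal S\subset N^\omega\ominus N$ be the linear span of the sets $Ns_kN$. Its $L^2$-closure is $(L^2(N)\otimes L^2(N))^{\oplus\infty}$. In the Fock model \cite{Sh99} we have $s_k=L_k+L_k^*$, where $L_k^*aL_l=\delta_{kl}\tau(a)$ for $a\in N$. Separating creation and annihilation parts gives
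\[
\|x\|\le\|E_N(x^*x)\|^{1/2}+\|E_N(xx^*)\|^{1/2}\qquad(x\in\mathcal S).
\]
So a subtracial $x\in\mathcal S$ has $\|x\|\le2$, and therefore $\|T_Zx\|_2\le2\delta$.

It remains to approximate a subtracial $\xi\in\overline{\mathcal S}$ by subtracial elements of $\mathcal S$. Choose $x_k\in\mathcal S$ with $x_k\to\xi$. Then $h_k=E_N(x_kx_k^*)$ converges in $L^1$ to some $h\le1$. For $b_k=\max(1,h_k)^{-1/2}$ we have
\[
\|(1-b_k)x_k\|_2^2\le\tau((h_k-1)_+)\le\|h_k-h\|_1\to0 .
\]
Define $b_k'$ in the same way from $E_N(x_k^*x_k)$. The elements $b_kx_kb_k'\in\mathcal S$ are subtracial and converge to $\xi$.
\end{proof}

\begin{prp}\label{transfer}
Put $\eta_n=20\kappa n^{-1/4}$. Every separable II$_1$ factor $N\equiv\Gamma_q(\R^n)$ contains an $\eta_n$-admissible $n$-tuple.
\end{prp}

\begin{proof}
Let $M=\Gamma_q(\R^n)$ and $\delta=5\kappa/\sqrt n$. Let $P_k$ be the projection onto $\cF^k(\R^n)$. By Theorem \ref{relations}, some finite truncation $F=\sum_{k\le k_0}q^kP_k$ of $q^D$ satisfies
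\begin{equation}\label{TF}
\|T_Xa-Fa\|_2\le\delta\|a\|\qquad(a\in M).
\end{equation}
It has the form $F(a)=\sum_\nu\tau(y_\nu a)z_\nu$ with $y_\nu,z_\nu\in M$. The dual form of \eqref{bozejko} is $\|P_ka\|_2\le C_q^{3/2}(k+1)\|a\|_1$. Hence $X$ satisfies (A1) and (A2) with constant $\delta$. The left side of (A3) for $X$ equals
\[
n^{-4}(\mathrm{Tr}\otimes\tau)((C^*C)^2)\le n^{-3}\|C\|^4\le(7\kappa)^4/n<\eta_n^4 .
\]
All these inequalities remain true for $X$ in any ultrapower $M^{\mathcal V}$.

Identify $M^{\mathcal V}$ with $N^{\mathcal U}$. Represent $X$ by self-adjoint tuples $Z^{(\iota)}$ in $N$ with entries of norm at most $R$. Represent $y_\nu,z_\nu$ by bounded families, and let $F^{(\iota)}$ be the corresponding maps on $N$.

For $\mathcal U$-almost all $\iota$, condition (A3) holds for $Z^{(\iota)}$ with constant $\eta_n$, because it involves finitely many moments. Also, for almost all $\iota$, conditions (A1), (A2) and \eqref{TF} hold in $N$ for $Z^{(\iota)},F^{(\iota)}$ with constant $2\delta$. Otherwise we could choose contractions violating one of them for almost every $\iota$. These would define contractions in $N^{\mathcal U}$ violating the same inequality with constant $\delta$.

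Fix such an $\iota$. Lemma \ref{finite-rank} gives (A4) with constant $4\delta\le\eta_n$.
\end{proof}

\section{Rigidity of admissible tuples}\label{sec:rigid}

In this section $A\lesssim B$ means $A\le cB$ for a constant $c$ depending only on $q$. We first show that a distance $\varepsilon$ improves to $\varepsilon^{3/2}$ after a unitary conjugation. This is where $q\ne0$ is essential.

\begin{prp}\label{gap}
Let $0<\varepsilon\le\frac1{2(R+1)}$ and $\eta=\varepsilon^3$. Let $N\subset\tilde N$ be II$_1$ factors, and let $X$ be an $\eta$-admissible tuple in $N$ such that
\begin{equation}\label{small}
\|T_Xa\|_2\le\eta\|a\|\qquad(a\in\tilde N\ominus N).
\end{equation}
Let $Z=\theta(X)$ for some $\theta\in\mathrm{Aut}(\tilde N)$, and assume $\|X-Z\|_2\le\varepsilon$. Then:
\begin{enumerate}
\item $|\Av_j\tau(X_jZ_j)|\ge\frac12$;
\item there are a unitary $u\in\tilde N$ and a tuple $A$ in $N$ with $\|uZu^*-A\|_2\lesssim\varepsilon^{3/2}$.
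\end{enumerate}
\end{prp}

\begin{proof}
Writing $a=E_Na+(a-E_Na)$ and using \eqref{small}, we see that $X$ satisfies (A1) and (A2) on all of $\tilde N$ with constant $3\eta$. So does $Z$. Put
\[
Sa=\Av_jX_jaZ_j,\qquad g=S1,\qquad Y=X-Z .
\]
By (A2), $\|T_X1-1\|_2\le\eta$. Since $T_X1-g=\Av_jX_jY_j$, we get
\begin{equation}\label{g}
\|1-g\|_2\le(R+1)\varepsilon\le\tfrac12 .
\end{equation}
This proves (1). All the elements constructed below have operator norm $\lesssim1$.

\emph{Step 1: $S$ satisfies {\rm(A1)}.} For polar decompositions $a=v|a|$ and $b=w|b|$,
\[
\tau(b^*X_jaZ_j)=\tau\big(w^*\,(|b^*|^{1/2}X_j|a^*|^{1/2})\,v\,(|a|^{1/2}Z_j|b|^{1/2})\big).
\]
The Cauchy--Schwarz inequality and (A1) therefore give
\begin{equation}\label{flat}
\begin{aligned}
|\tau(b^*Sa)|&\le\tau(|b^*|\,T_X|a^*|)^{1/2}\,\tau(|b|\,T_Z|a|)^{1/2}\\
&\le\Lambda\|a\|_1\|b\|_1+3\eta\|a\|\|b\| .
\end{aligned}
\end{equation}

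\emph{Step 2: $SY_i$ is close to $N$.} Let $B_i=T_XY_i-SY_i=\Av_jX_jY_iY_j$. Then $\|B_i\|_1\le R\varepsilon\|Y_i\|_2$. By (A1) and \eqref{flat},
\[
\|B_i\|_2^2=\tau(B_i^*T_XY_i)-\tau(B_i^*SY_i)\lesssim\|Y_i\|_1\|B_i\|_1+\eta\lesssim\varepsilon\|Y_i\|_2^2+\eta .
\]
So $\|B\|_2\lesssim\varepsilon^{3/2}$. Define self-adjoint elements $m_i=q^{-1}T_X(E_NY_i)$ of $N$. By \eqref{small},
\begin{equation}\label{Sm}
\|SY-qm\|_2\lesssim\varepsilon^{3/2}.
\end{equation}

\emph{Step 3: $g$ almost intertwines $Z$ with a tuple in $N$.} We have
\[
SX_i-qX_ig=\Av_jc_{ij}(X)Z_j,\qquad SZ_i-qgZ_i=\big(\Av_jc_{ij}(Z)X_j\big)^* .
\]
By \eqref{box}, $\|SY-q(Xg-gZ)\|_2\le2R\eta$. Combining this with \eqref{Sm} and dividing by $q$ gives $\|Xg-gZ-m\|_2\lesssim\varepsilon^{3/2}$.

Put $b_i=m_i(1-g)(1-g)^*$. Then $\|b_i\|_1\lesssim\varepsilon^2$ by \eqref{g}, so (A1) yields
\[
\|m_i(1-g)\|_2^2=q^{-1}\tau\big(b_i^*T_X(E_NY_i)\big)\lesssim\varepsilon^2\|Y_i\|_2+\eta .
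\]
Thus $\|m-mg\|_2\lesssim\varepsilon^{3/2}$. The self-adjoint tuple $A=X-m$ lies in $N$ and satisfies
\begin{equation}\label{intertwine}
\|Ag-gZ\|_2\lesssim\varepsilon^{3/2}.
\end{equation}

\emph{Step 4: $g$ is close to a multiple of a unitary.} Let $h=g^*g$. Then
\[
Z_ih-hZ_i=g^*(A_ig-gZ_i)-(A_ig-gZ_i)^*g .
\]
Also $T_Zh-h=\Av_jZ_j(hZ_j-Z_jh)+(T_Z1-1)h$. Hence $\|T_Zh-h\|_2\lesssim\varepsilon^{3/2}$, and (A2) gives $\|h-\tau(h)1\|_2\lesssim\varepsilon^{3/2}$.

Put $c=\|g\|_2$, so that $c\ge\frac12$ by \eqref{g}. Write $g=u|g|$ with $u$ unitary. Then
\[
\|g-cu\|_2\le c^{-1}\|h-c^2\|_2\lesssim\varepsilon^{3/2}.
\]
Substituting in \eqref{intertwine} proves (2).
\end{proof}

\begin{dfn}
A \emph{rotation} of a II$_1$ factor $M$ consists of a II$_1$ factor $\tilde M\supset M$, a pointwise $\|\cdot\|_2$-continuous one-parameter group $(\alpha_s)$ in $\mathrm{Aut}(\tilde M)$, and $\beta\in\mathrm{Aut}(\tilde M)$, such that:
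\begin{enumerate}
\item $\beta|_M=\mathrm{id}$ and $\beta\alpha_s=\alpha_{-s}\beta$;
\item $L^2(\tilde M)$ is a coarse $M$-$M$ bimodule for the actions $\xi\mapsto x\xi\alpha_{\pi/2}(y)$.
\end{enumerate}
\end{dfn}

This is a form of Popa's s-malleability \cite{Po06b}.

\begin{thm}\label{rigid}
There is $\eta_0=\eta_0(q)>0$ with the following property. Let $(\tilde M,\alpha,\beta)$ be a rotation of $M$, and let $p\in M$ be a nonzero projection. Put $N=pMp$ and $\tilde N=p\tilde Mp$. For every $\eta_0$-admissible tuple $X$ in $N$, there is a contraction $a\in\tilde N\ominus N$ with $\|T_Xa\|_2>\eta_0$.
\end{thm}

\begin{proof}
Choose $\varepsilon=\varepsilon(q)$ as in Proposition \ref{gap}, so small that the bound in part (2) is less than $\varepsilon/2$. Put $\eta_0=\varepsilon^3$. Suppose that no such $a$ exists, so that \eqref{small} holds.

In this proof we scale the $2$-norm of $\tilde M$ so that $\|p\|_2=1$. Define
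\[
d(s)=\inf\big\{\|v\alpha_s(X)v^*-X\|_2\ \big|\ v\in\tilde M\text{ unitary},\ v\alpha_s(p)v^*=p\big\}.
\]
Equivalent projections which are close in $2$-norm are conjugate by a unitary close to $1$ in $2$-norm. Hence $d(s)\to0$ as $s\to0$.

We claim that $d(s)<\varepsilon$ implies $d(2s)<\varepsilon$. Let $v$ witness $d(s)<\varepsilon$. Then $\mathrm{Ad}(v)\alpha_s$ restricts to an automorphism of $\tilde N$. Take $u$ and $A$ from Proposition \ref{gap}, and put $w=(u+1-p)v$. We have $w\alpha_s(p)w^*=p$ and $\|w\alpha_s(X)w^*-A\|_2<\varepsilon/2$. Since $\beta$ fixes $A$ and $X$,
\[
\|w\alpha_s(X)w^*-\beta(w)\alpha_{-s}(X)\beta(w)^*\|_2<\varepsilon .
\]
So $v'=\alpha_s(\beta(w)^*w)$ satisfies $v'\alpha_{2s}(p)v'^*=p$ and $\|v'\alpha_{2s}(X)v'^*-X\|_2<\varepsilon$. This proves the claim.

Starting from $s=2^{-k}\pi$ with $k$ large, we obtain $d(\pi/2)<\varepsilon$. Let $v$ witness this, and put $Z=v\alpha_{\pi/2}(X)v^*$. The vector $\xi=pv$ is subtracial in the coarse $N$-$N$ bimodule $pL^2(\tilde M)\alpha_{\pi/2}(p)$. By (A4),
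\[
|\Av_j\tau(X_jZ_j)|=|\langle T_X\xi,\xi\rangle|\le\eta_0<\tfrac12 .
\]
This contradicts Proposition \ref{gap}(1).
\end{proof}

\section{Small corners of $q$-Gaussian factors}\label{sec:corner}

In this section $H$ is a real Hilbert space with orthonormal basis $e_1,\dots,e_n$, where $n\geq2$, and $M=\Gamma_q(H)$. The symbols $\ell_i,r_i$ refer only to this basis. They act on $\cF(V)$ for a finite-dimensional $V\supset H$. Subsections \ref{ss:primary} and \ref{ss:two} apply to every $q\in(-1,1)$.

\subsection{Primary vectors}\label{ss:primary}
Let $U\subset V$ be a subspace. Let $v,v'$ be homogeneous vectors killed by $\ell(e)^*$ for all $e\in U$. By \eqref{leibniz}, these operators act on $u\cdot v$ through $u$ alone. Hence
\begin{equation}\label{vacuum}
\langle u\cdot v,u'\cdot v'\rangle=\langle u,u'\rangle\langle v,v'\rangle,\qquad x(u\cdot v)=(xu)\cdot v
\end{equation}
for $u,u'\in\cF(U)$ and $x\in\Gamma_q(U)$. The mirror statement holds on the right. Thus the two multiplications agree on such vectors.

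Call a homogeneous unit vector $v$ \emph{primary} if $\ell_i^*v=r_i^*v=0$ for all $i$. Let $[v]$ be the closed span of the vectors $u\cdot v\cdot u'$ with $u,u'\in T(H)$. For one generator, the following decomposition appears in the work of Lin and Stanford \cite{LS23}.

\begin{lem}\label{primary}
Let $\cP\subset\cF(V)$ be a closed graded subspace invariant under all $\ell_i,r_i,\ell_i^*,r_i^*$. Then $\cP=\bigoplus_v[v]$ for an orthonormal family of primary vectors, finitely many in each degree. Each $[v]$ is an $M$-$M$ bimodule, and it is coarse if $nq^{2|v|}<1$.
\end{lem}

\begin{proof}
In each degree choose an orthonormal basis of the common kernel of the $\ell_i^*,r_i^*$ in $\cP$. By \eqref{comm}, the resulting spaces $[v]$ are invariant and mutually orthogonal. The orthogonal complement of their sum in $\cP$ is graded and invariant. A unit vector of lowest degree in it would be primary, so the complement is zero.

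Induction on $|u|+|u'|$ shows that $v$ generates $[v]$ as a bimodule. Put $d=|v|$. By \eqref{leibniz}, $\ell_i^*(v\cdot u')=q^dv\cdot\ell_i^*u'$. Hence $\langle u\cdot v,v\cdot u'\rangle=\langle q^{dD}u,u'\rangle$, and \eqref{vacuum} gives
\[
\langle xvy,v\rangle=\langle q^{dD}x,y^*\rangle\qquad(x,y\in M).
\]
If $nq^{2d}<1$, then $q^{dD}$ is a Hilbert--Schmidt operator on $\cF(H)$. The functional above then has a density in $L^2(M\bar\otimes M^{\mathrm{op}})$. So it extends to a normal state of $M\bar\otimes M^{\mathrm{op}}$, and $[v]$ is coarse.
\end{proof}

Let $H'$ be a copy of $H$ and $\tilde M=\Gamma_q(H\oplus H')$. Orthogonal transformations of $H\oplus H'$ induce automorphisms of $\tilde M$ \cite{BKS97}. Let $\alpha_s$ be induced by the rotation through the angle $s$, and $\beta$ by $1\oplus(-1)$.

\begin{lem}\label{rotation}
The triple $(\tilde M,\alpha,\beta)$ is a rotation of $M$.
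\end{lem}

\begin{proof}
Only coarseness of $L^2(\tilde M)$ over $\Gamma_q(H)$ and $\alpha_{\pi/2}(M)=\Gamma_q(H')$ needs proof. Repeat the preceding argument with the operators $\ell(e)$, $e\in H$, and $r(f)$, $f\in H'$. It decomposes $L^2(\tilde M)$ into cyclic bimodules generated by unit vectors $v$ killed by all these $\ell(e)^*$ and $r(f)^*$. Now $\ell(e)^*(v\cdot u')=0$ for $u'\in T(H')$. Hence $\langle xvy,v\rangle=\tau(x)\tau(y)$.
\end{proof}

\subsection{Products of two copies}\label{ss:two}
Let $V=H\oplus H_1\oplus H_2$, where $H_1,H_2$ are copies of a finite-dimensional space $W$. Put $M_i=\Gamma_q(H\oplus H_i)$ and $\cE_i=\cF(H\oplus H_i)\ominus\cF(H)$. For $a$ in $\Gamma_q(H\oplus W)$, or a matrix over it, let $a_1,a_2$ be its two copies.

\begin{lem}\label{square}
Let $p\in M\otimes M_k(\C)$ be a nonzero projection. Put $N=p(M\otimes M_k(\C))p$ and $\tilde N=p(\Gamma_q(H\oplus W)\otimes M_k(\C))p$. Let $Z$ be a self-adjoint tuple in $N$ with $\|Z_j\|\le R$, for some $R>0$. Then every contraction $a\in\tilde N\ominus N$ satisfies
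\[
\|T_Za\|_2^4\le R^6\,\|T_Z(a_1a_2^*)\|_2 ,
\]
where the trace is normalized on the corner.
\end{lem}

\begin{proof}
The element $b=R^{-2}T_Za$ is a contraction, and
\[
\|T_Za\|_2^2=R^2\,\Av_j\tau\big(E_N(b^*Z_ja)Z_j\big)\le R^3\big(\Av_j\|E_N(b^*Z_ja)\|_2^2\big)^{1/2}.
\]
Since $\cE_1\perp\cE_2$, we have $\|E_Nx\|_2^2=\tau(x_1x_2^*)$ for $x\in\tilde N$. Hence
\[
\Av_j\|E_N(b^*Z_ja)\|_2^2=\tau\big(b_2b_1^*\,T_Z(a_1a_2^*)\big)\le\|T_Z(a_1a_2^*)\|_2.\qedhere
\]
\end{proof}

We next convert such products into concatenations. Consider the words in letters from $H,H_1,H_2$ which contain letters from both $H_1$ and $H_2$, with all letters from $H_1$ preceding all letters from $H_2$. From now on $\cP$ denotes their closed span. It satisfies the hypothesis of Lemma \ref{primary}. Put
\[
\cR=\cE_1\cap\bigcap_i\ker r_i^*,\qquad\cL=\cE_2\cap\bigcap_i\ker\ell_i^* .
\]

\begin{lem}\label{coordinates}
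Concatenation defines unitaries
\[
\cR\otimes\cF(H)\cong\cE_1,\qquad\cF(H)\otimes\cL\cong\cE_2,\qquad\cR\otimes\cF(H)\otimes\cL\cong\cP .
\]
Let $Q_m$ be the projection of $\cP$ onto $\cR\otimes\cF^{\le m}(H)\otimes\cL$. There are constants $c_m$ such that, for all $a\in M_1\ominus M$ and $b\in M_2\ominus M$,
\[
ab\in\cP,\qquad\|Q_m(ab)\|_2\le c_m\|a\|_2\|b\|_2 .
\]
\end{lem}

\begin{proof}
The first two maps are isometric by \eqref{vacuum}. They are onto by the lowest degree argument of Lemma \ref{primary}. The third is unitary by \eqref{vacuum} with $U=H\oplus H_1$, since $\cL$ is killed by $\ell(e)^*$ for every $e$ in this space.

Choose homogeneous orthonormal bases $\{\rho\}$ of $\cR$ and $\{\lambda\}$ of $\cL$. Then $a=\sum\rho\cdot a_\rho$ and $b=\sum b_\lambda\cdot\lambda$, where $a_\rho=E_M(\rho^*a)$ and $b_\lambda=E_M(b\lambda^*)$ lie in $M$. By \eqref{vacuum} and its mirror image,
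\[
ab=\sum_\lambda(ab_\lambda)\cdot\lambda=\sum_{\rho,\lambda}\rho\cdot(a_\rho b_\lambda)\cdot\lambda .
\]
The space $\cF^{\le m}(H)$ is a finite-dimensional subspace of $M$. So the projection onto it has a finite norm $c_m$ as a map from $L^1(M)$ to $L^2(M)$. Thus
\[
\|Q_m(ab)\|_2^2\le c_m^2\sum_{\rho,\lambda}\|a_\rho b_\lambda\|_1^2\le c_m^2\|a\|_2^2\|b\|_2^2.\qedhere
\]
\end{proof}

\subsection{Iterated $q$-commutators}
We return to $q\neq0$. We will show that $Q_m\to1$ in norm on each $[v]\subset\cP$. This requires coordinates on $[v]$ with bounds independent of the degree. Define
\[
\ad(e_i)\xi=e_i\cdot\xi-q^{|\xi|}\xi\cdot e_i,\qquad\ad(e_{i_1}\cdots e_{i_k})=\ad(e_{i_1})\cdots\ad(e_{i_k}),
\]
and extend linearly. The factorization in the next proof is of the type used by Zagier \cite{Za92}. In this subsection, norms of vectors are Hilbert space norms.

\begin{lem}\label{lower}
Let $v$ be primary of degree $d\ge1$. Every $\zeta$ in a dense subspace of $[v]$ can be written as a finite sum $\sum_\nu u_\nu\cdot v\cdot u_\nu'$, with $u_\nu,u_\nu'\in T(H)$ and
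\[
\Big\|\sum_\nu u_\nu\otimes u'_\nu\Big\|_{\cF(H)\otimes\cF(H)}\le\kappa C_q^{3/2}\|\zeta\| .
\]
\end{lem}

\begin{proof}
Expand $\ad(u)v$ for a word $u$ of length $k$. Sending the letter in position $a$ to the right contributes the factor $-q^{d+k-a}$. For $|J|=j$ we have $\sum_{a\in J}(k-a)=\mathrm{inv}(J)+\binom j2$. Writing $\Delta_j(u)=\sum u_{(1)}\otimes u_{(2)}$, we obtain
\begin{equation}\label{ad}
\ad(u)v=\sum_{j\ge0}(-1)^jq^{dj+\binom j2}\sum u_{(1)}\cdot v\cdot u_{(2)}^{\mathrm{rev}} .
\end{equation}

By \eqref{comm}, the operators $\ad(e_j)=\ell_j-r_jq^D$ preserve $\bigcap_i\ker r_i^*$, and
\[
\ell_i^*\,\ad(e_j)=\delta_{ij}(1-q^{2D})+q\,\ad(e_j)\,\ell_i^* .
\]
Consequently, for $u'\in\cF^k(H)$,
\begin{equation}\label{adstar}
r_i^*\ad(u')v=0,\qquad\ell_i^*\ad(u')v=\ad\big((\ell_i^*-q^{2d+k-1}r_i^*)u'\big)v .
\end{equation}

Define a positive operator $G_k$ on $\cF^k(H)$ by $\langle G_ku,u'\rangle=\langle\ad(u)v,\ad(u')v\rangle$. By \eqref{ad} and the first identity in \eqref{adstar}, this number equals $\langle u\cdot v,\ad(u')v\rangle$. The second identity then gives
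\[
G_k=(1-q^{2d+k-1}\sigma_k)(1\otimes G_{k-1}),\qquad G_0=1,
\]
where $\sigma_k$ moves the first letter of a word to the end. The operator $\sigma_k$ is unitary for the undeformed tensor norm. In that norm,
\[
\|G_k^{-1}\|\le\prod_{j=1}^k(1-|q|^{2d+j-1})^{-1}\le C_q .
\]
So all eigenvalues of $G_k$ are at least $C_q^{-1}$, and $G_k\ge C_q^{-1}$ on $\cF^k(H)$.

Let $\omega=\sum u\otimes u'\in T(H)\otimes T(H)$ and $\zeta=\sum(\ad(u)v)\cdot u'$. These vectors $\zeta$ form a subspace of $[v]$ which contains $v$ and is invariant under all $\ell_i,r_i$. So it is dense. By \eqref{adstar} and the mirror image of \eqref{vacuum}, $\|\omega\|\le C_q^{1/2}\|\zeta\|$.

Finally, \eqref{ad} writes $\zeta$ in the required form. Its $j$-th term is obtained from $\omega$ by $\Delta_j$, a reversal and a concatenation. By \eqref{rows}, it contributes a tensor of norm at most $|q|^jC_q\|\omega\|$. Summing over $j$ finishes the proof.
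\end{proof}

\begin{lem}\label{tail}
For every primary $v\in\cP$, we have $\|(1-Q_m)|_{[v]}\|\to0$ as $m\to\infty$.
\end{lem}

\begin{proof}
The vector $v$ is a finite linear combination of words $v_1\cdot v_2$ with $v_1\in\cE_1$ and $v_2\in\cE_2$. Fix one of them and put $e=|v_1|$. For $u\in T(H)$, let $A_ju$ be the component of $u\cdot v_1$ in $\cR\otimes\cF^j(H)$. It is the orthogonal projection of $\Delta_j(u\cdot v_1)$ onto that space. By \eqref{Delta},
\[
\Delta_j(u\cdot v_1)=\sum_{i=0}^{\min(j,e)}q^{(j-i)(e-i)}\Delta_{j-i}(u)\cdot\Delta_i(v_1),
\]
with concatenation in each tensor factor. The term $i=e$ has a letter from $H_1$ in its second factor, so it does not contribute to $A_ju$. In the other terms $e-i\geq1$. Hence \eqref{rows} gives
\[
\|A_j\|\le eC_q^2|q|^{j-e}\|v_1\| .
\]
By reversal, the component $B_ju'$ of $v_2\cdot u'$ in $\cF^j(H)\otimes\cL$ satisfies $\|B_j\|=O(|q|^j)$ as well.

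Let $\omega=\sum u_\nu\otimes u_\nu'$. The component of $\sum u_\nu\cdot v_1\cdot v_2\cdot u'_\nu$ in $\cR\otimes\cF^k(H)\otimes\cL$ is obtained from the tensors $(A_j\otimes B_{k-j})\omega$, $0\le j\le k$, by concatenating the two middle factors and adding. Its norm is $O((k+1)|q|^k)\|\omega\|$. By Lemma \ref{lower}, there is a constant $c(v)$ such that
\[
\|(1-Q_m)\zeta\|\le c(v)\sum_{k>m}(k+1)|q|^k\,\|\zeta\|\qquad(\zeta\in[v]).\qedhere
\]
\end{proof}

\subsection{Corners of small trace}
Let $\tilde M=\Gamma_q(H\oplus H')$ as in Lemma \ref{rotation}.

\begin{prp}\label{corner}
For every $\eta>0$ there is $t_0=t_0(q,n,\eta)>0$ with the following property. Let $p\in M$ be a projection with $0<\tau(p)\le t_0$, and let $Z$ be an $\eta$-admissible tuple in $N=pMp$. Then
\[
\|T_Za\|_2^4\le2R^6\eta
\]
for every contraction $a\in p\tilde Mp\ominus N$, where the trace is normalized on the corner.
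\end{prp}

\begin{proof}
Take $W=H'$, and decompose $\cP$ as in Lemma \ref{primary}. Let $\Pi$ be the projection onto the sum of the finitely many $[v]$ with $nq^{2|v|}\ge1$. It commutes with both actions of $M$, and $(1-\Pi)\cP$ is coarse. By Lemma \ref{tail}, $\varepsilon_m=\|\Pi(1-Q_m)\|$ tends to $0$. Choose first $m$ and then $t_0$ so that
\[
R^2(c_m\sqrt{t_0}+\varepsilon_m)\le\eta .
\]

Let $t=\tau(p)\le t_0$ and $\zeta=a_1a_2^*$. In the norm of $\cF(V)$, each of $a_1,a_2^*,\zeta$ has length at most $\sqrt t$. Lemma \ref{coordinates} gives $\zeta\in\cP$ and
\[
\|\Pi\zeta\|_{\cF(V)}\le\|Q_m\zeta\|_{\cF(V)}+\varepsilon_m\|\zeta\|_{\cF(V)}\le c_mt+\varepsilon_m\sqrt t .
\]
Normalizing the trace on the corner divides lengths by $\sqrt t$. So $\|T_Z\Pi\zeta\|_2\le\eta$. The vector $(1-\Pi)\zeta$ is subtracial in a coarse $N$-$N$ bimodule, so (A4) gives $\|T_Z(1-\Pi)\zeta\|_2\le\eta$. Hence $\|T_Z\zeta\|_2\le2\eta$, and Lemma \ref{square} applies.
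\end{proof}

\section{First-order fundamental groups}\label{sec:app}

We now combine the preceding sections. Fix $0<|q|<1$. Recall $\eta_n=20\kappa n^{-1/4}$ from Proposition \ref{transfer} and $\eta_0$ from Theorem \ref{rigid}. Choose $n_0(q)\geq2$ such that
\begin{equation}\label{n0}
\eta_n\le\eta_0\quad\text{and}\quad2R^6\eta_n\le\eta_0^4\qquad\text{for all }n\ge n_0(q).
\end{equation}

\begin{thm}\label{main}
Let $n\ge n_0(q)$ and $M=\Gamma_q(\R^n)$. Then $M^s\equiv M^t$ if and only if $s=t$. In particular $\Ffo(M)=\{1\}$, and $\mathfrak F(M^{\mathcal U})=\{1\}$ for every ultrafilter $\mathcal U$.
\end{thm}

\begin{proof}
Suppose that the group $\Ffo(M)$ is nontrivial. Then it contains arbitrarily small numbers. So there is a projection $p\in M$ with $0<\tau(p)\le t_0(q,n,\eta_n)$ and $N=pMp\equiv M$.

By Proposition \ref{transfer}, $N$ contains an $\eta_n$-admissible tuple $Z$. By Proposition \ref{corner} and \eqref{n0}, $\|T_Za\|_2\le\eta_0$ for every contraction $a\in p\tilde Mp\ominus N$. This contradicts Theorem \ref{rigid} for the rotation of Lemma \ref{rotation}. Hence $\Ffo(M)=\{1\}$.

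If $M^s\equiv M^t$, then $s/t\in\Ffo(M)$, so $s=t$. Finally $\mathfrak F(M^{\mathcal U})\subset\Ffo(M)$.
\end{proof}

\begin{thm}\label{others}
\begin{enumerate}
\item If $n\ge n_0(q)$, then $\Gamma_q(\R^n)\not\equiv L(\mathbb F_r)$ for all $1<r\le\infty$.
\item Let $q'\in(-1,1)$ and $m\ge2$. There is $n_1(q,q',m)$ such that $\Gamma_q(\R^n)\not\equiv\Gamma_{q'}(\R^m)^t$ for all $n\ge n_1(q,q',m)$ and all $t>0$.
\end{enumerate}
\end{thm}

\begin{proof}
A rotation of $M$ induces one of $M\otimes M_k(\C)$. So Theorem \ref{rigid} applies to all amplifications of $M$.

(1) By \cite{Dy94,Ra94}, $N=L(\mathbb F_r)$ is an amplification of $M=L(\mathbb F_2)$ or of $M=L(\mathbb F_\infty)$. Rotating free semicircular generators gives a rotation with $\tilde M=M*M$. Here $L^2(\tilde M)\ominus L^2(M)$ is coarse. By (A4), an $\eta_0$-admissible tuple in $N$ would contradict Theorem \ref{rigid}. Now apply Proposition \ref{transfer}.

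(2) Let $H=\R^m$ and $N=p(\Gamma_{q'}(H)\otimes M_k(\C))p$. Suppose $N\equiv\Gamma_q(\R^n)$, and take an $\eta_n$-admissible tuple $Z$ in $N$. For finite-dimensional $W$, let $\cP_d(W)$ be the closed span, in the $q'$-Fock space of $H\oplus W$, of the words with at least $d$ letters from $W$. Let $\gamma_d$ be the supremum of $\|T_Za\|_2$ over all $W$ and all contractions $a\in p(\Gamma_{q'}(H\oplus W)\otimes M_k(\C))p$ with entries in $\cP_d(W)$.

Left multiplication by $M_1$ preserves the number of letters from $H_2$. Right multiplication by $M_2$ preserves the number of letters from $H_1$. So $a_1a_2^*$ has entries in $\cP_{2d}(W\oplus W)$, and Lemma \ref{square} gives $\gamma_d^4\le R^6\gamma_{2d}$ for $d\geq 1$.

Fix a power $d$ of $2$ with $m|q'|^{2d}<1$. Then $\cP_d(W)$ is coarse by Lemma \ref{primary}, so $\gamma_d\le\eta_n$ by (A4). It follows that $\gamma_1\le\eta_0$ and $\eta_n\le\eta_0$ once $n$ exceeds a bound depending only on $q,q',m$. This contradicts Theorem \ref{rigid}.
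\end{proof}

\begin{rmk}
The number $n_0(q)$ is effective, and we have not tried to optimize it. By \cite{GS14}, Theorem \ref{C} fails without a lower bound on $n$ depending on $q$. Our argument does not determine $\Ffo(\Gamma_q(\R^n))$ for small $n$.
\end{rmk}

\end{document}
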